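\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\Cc}{\widehat{\C}}
\newcommand{\sm}{\setminus}
\newcommand{\ovl}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[2]{\smallskip\noindent\emph{Step #1: #2.}}
\DeclareMathOperator{\diam}{diam}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{Uniform rigidity and local connectivity in Newton dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a uniform version of the dynamical rigidity theorem of Drach and Schleicher for Newton maps of polynomials, and we extend it into the embedded polynomial Julia sets. The iterated preimages of a small neighborhood shrink to points at every Julia point outside finitely many little Julia sets, at every repelling periodic point, and along the boundaries of all attracting and parabolic Fatou components (parabolic cycles excepted). It follows that every Newton map without Siegel disks has locally connected Julia set, in all degrees and with Cremer points allowed. The same holds for every cubic Newton map.

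Our main tool is a Mother Hedgehog for arbitrary polynomials. We obtain it by a maximum principle from the a priori bounds that Dudko, Luo and Zhang proved for polynomials of Zakeri type.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Rigidity, carrots, and local connectivity}

This paper is about the small-scale dynamics of the Newton map $N_p(z)=z-p(z)/p'(z)$ of a polynomial $p$. We want to know where backward iteration contracts uniformly, without any assumption on the critical orbits or the indifferent cycles.

The starting point is the dynamical rigidity theorem of Drach and Schleicher \cite[Theorem~A]{DS}. A puzzle cuts the complement of the root basins into \emph{fibers}. Each fiber is either a point or is eventually mapped onto one of finitely many periodic fibers that are filled Julia sets of polynomial-like restrictions. We reserve the name \emph{little Julia set} for these periodic fibers. The theorem concerns one nest of puzzle pieces at a time, and it makes no assertion about points of little Julia sets.

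Both limitations matter for the topology of the Julia set. Call a family of sets \emph{null} if, for each $\eps>0$, only finitely many members have diameter greater than $\eps$. By Whyburn's criterion \cite{Why}, a connected Julia set is locally connected if and only if the Fatou components have locally connected boundaries and form a null family. Now a root basin may touch a little Julia set at a periodic point $\beta$. Copies of this basin, called \emph{carrots}, are then attached at the iterated preimages of $\beta$. Their size depends on the critical orbits inside the little Julia set, which may accumulate at $\beta$. If there is a Cremer point, the usual pairs of periodic rays need not be available to isolate $\beta$. This difficulty was pointed out by Zeng \cite{Ze}, and we resolve it here.

\subsection{Statement of results on Newton maps}

A \emph{pullback of order $n$} of a set $V$ under a map $f$ is a component of $f^{-n}(V)$. A point is \emph{shrinking} if it has a neighborhood whose pullbacks have diameters tending to zero, uniformly as the order tends to infinity. Triviality of a fiber controls one nest of pullbacks, while this property controls all pullbacks at once. We call a Fatou component \emph{attracting}, \emph{parabolic} or \emph{Siegel} according to the periodic component on which it lands. Components of root basins count as attracting.

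\begin{MainTheorem}[Uniform dynamical rigidity for Newton maps]\label{A}
Let $N_p$ be a Newton map of degree at least $2$. Its non-trivial fibers form a null family, and every $z\in J(N_p)$ satisfies exactly one of the following:
\begin{enumerate}
\item[(S)] $z$ is \textbf{S}hrinking;
\item[(R)] $z$ lies in one of the finitely many little Julia sets, and the corresponding point of the straightened \textbf{R}enormalization is not shrinking.
\end{enumerate}
Case \textup{(S)} holds whenever $z$ is eventually mapped to a repelling cycle. It also holds whenever $z$ lies on the boundary of an attracting or parabolic Fatou component and is not itself a parabolic periodic point.
\end{MainTheorem}

Case (R) cannot be dropped, since indifferent periodic points are never shrinking. Our second result shows that only Siegel disks can obstruct local connectivity.

\begin{MainTheorem}[Local connectivity of Newton Julia sets]\label{B}
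The attracting and parabolic Fatou components of every Newton map form a null family. The Julia set $J(N_p)$ is locally connected if and only if, within each little Julia set, the Siegel components have locally connected boundaries and form a null family.
\end{MainTheorem}

\begin{corollary}[Newton maps without Siegel disks]\label{C:noSiegel}
Every Newton map without Siegel disks has locally connected Julia set. \qed
\end{corollary}

Recent work on quadratic Siegel disks \cite{DLim,DLL,Lim} verifies the condition in Theorem~\ref{B} for quadratic renormalizations with arbitrary rotation number. This gives the next corollary, whose last sentence is Roesch's Conjecture~8.7 in \cite{Roe}.

\begin{corollary}[Quadratic Siegel disks and cubic Newton maps]\label{C:cubic}
Suppose that every little Julia set of $N_p$ that contains a Siegel disk is the filled Julia set of a quadratic-like restriction of an iterate of $N_p$. Then $J(N_p)$ is locally connected. In particular, every cubic Newton map has locally connected Julia set.
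\end{corollary}

\begin{remark}
It is suggested in \cite{DS} that \emph{all} Newton Julia sets may be locally connected. We do not prove this. By Theorem~\ref{B}, what remains is a question about Siegel disks of polynomials of degree at least $3$. It includes the local connectivity of their boundaries, which is open.
\end{remark}

\subsection{Polynomials and their hedgehogs}

Inside the little Julia sets we use the following theorem. For connected Julia sets, its last assertion is the non-Siegel part of \cite[Conjecture~1.1]{Ze}.

\begin{MainTheorem}[Shrinking for polynomials]\label{C}
Let $f$ be a polynomial with connected Julia set. Every point that is eventually mapped to a repelling cycle is shrinking. So is every boundary point of a bounded attracting or parabolic Fatou component, except for the parabolic periodic points. These components form a null family.
\end{MainTheorem}

To prove it, we cut the Julia set along iterated preimages of the following object. Its existence is part of \cite[Conjecture~II]{DLZ}; we do not address uniqueness.

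\begin{MainTheorem}[Mother Hedgehogs for all polynomials]\label{D}
Every irrationally indifferent fixed point of a polynomial $f$ of degree at least $2$ lies in a full continuum $H$ such that $f\colon H\to H$ is a homeomorphism, $\partial H$ contains a critical point, and $H$ contains no other periodic point.
\end{MainTheorem}

\medskip\noindent\emph{Earlier work.}
Roesch \cite{Roe} proved local connectivity for many cubic Newton maps. In all degrees, the boundaries of root basins and the Julia sets of non-renormalizable Newton maps are locally connected \cite{WYZ,DS}. Corollary~1.2 of \cite{DS} asserts local connectivity under a hypothesis on the Fatou components of the embedded polynomials, and Corollary~1.3 there deduces it for cubic maps without Siegel disks. Zeng \cite{Ze} observed that the argument does not address the carrots, and we do not use these two corollaries. He proved that the Fatou components of a polynomial without irrationally indifferent cycles form a null family, and deduced local connectivity for Newton maps without such cycles. To our knowledge this was the strongest result valid in all degrees. For Siegel polynomials of bounded type, see \cite{DY}.

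Mother Hedgehogs were constructed by Dudko and Lyubich \cite{DL} for quadratic polynomials, and by Dudko, Luo and Zhang \cite{DLZ} for polynomials of Zakeri type, where the hedgehog contains all critical points. Their a priori bounds are an essential input for us (Theorem~\ref{T:PS}). The idea of moving all critical points to the Siegel boundary by a maximum principle goes back to Shishikura and Zhang \cite{Zh2}. Buff, Ch\'eritat and Roesch \cite{BCR} applied it to the conformal radius; we apply it to a measure of injectivity. Section~\ref{S:walls} adapts the coding trees of Przytycki and Zdunik \cite{PZ}. Section~\ref{S:general} uses familiar first-entry arguments from puzzle theory, as in \cite{KvS,RY,DS}.

\medskip\noindent\textbf{Notation.}
We write $f^n$ for iterates and $J(f)$ for the Julia set. Orbits include their starting point. A compact set is \emph{full} if its complement is connected. A \emph{hole} of a compact set in $\C$ is a bounded complementary component, and its \emph{hull} is obtained by filling all holes. Standard facts, including the landing of periodic rays and the Snail Lemma, can be found in \cite{Mi}.

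\section{On general pullbacks}\label{S:general}

In this section $f$ is a rational map of degree $d\ge2$, and diameters are spherical.

\subsection{Shrinking points}

The preimage components of a small connected set are uniformly small. This has three consequences that we use freely. The shrinking points of $f$ and of its iterates coincide. A point $x$ is shrinking if and only if all points of $f^{-1}(x)$ are. The preimage components of the members of a null family of connected sets form a null family.

\begin{lemma}[Shrinking Lemma \cite{LM}]\label{L:shrink}
Let $\hat V$ be a Jordan disk that meets $J(f)$, let $V\Subset\hat V$, and let $D\ge1$. Consider the pullbacks of $V$ of order $n$ that lie in pullbacks of $\hat V$ on which $f^n$ has degree at most $D$. Their diameters tend to zero uniformly as $n\to\infty$. \qed
\end{lemma}

\begin{lemma}[From a renormalization to the whole map]\label{L:global}
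Let $G$ be a polynomial-like restriction of $f$ with connected filled Julia set $K$. We allow degree one, in which case $K$ is a repelling fixed point. Suppose that all points of $K^*:=f^{-1}(K)\sm K$ are shrinking. Then a point of $K$ is shrinking for $f$ if and only if it is shrinking for $G$. In particular, a repelling fixed point is shrinking if all its other preimages are.
\end{lemma}

\begin{proof}
One implication is trivial. For the other, cover the compact set $K^*$ by finitely many open sets with shrinking pullbacks. Let $x\in K$ be shrinking for $G$, and let $V$ be a small disk around $x$. Then all $G$-pullbacks of $V$ are small and meet $K$. So every component of the $f$-preimage of a $G$-pullback is either a $G$-pullback or lies in one of the chosen open sets.

Hence an $f$-pullback of $V$ of order $n$ is either a $G$-pullback, or a pullback of order $n-j$ of a set $V_j$ that lies in one of these open sets. Here $\diam V_j\to0$ uniformly as $j\to\infty$. Such a pullback is small if $n-j$ is large. It is also small if $n-j$ is bounded and $j$ is large.
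\end{proof}

\subsection{Webs and their pieces}

A \emph{web} is a closed forward invariant set $E$ with more than one point such that all sets $E_n:=f^{-n}(E)$ are connected. For a polynomial, every non-degenerate forward invariant continuum containing $\infty$ is a web. The components of $\Cc\sm E_n$ are the \emph{pieces of depth $n$}, and $P_n(x)$ denotes the one containing $x$. Pieces are simply connected, and any two are nested or disjoint.

By the maximum principle, all pullbacks of a Jordan disk disjoint from $E$ are simply connected. So the degree of such a pullback is at most $d^k$, where $k$ is the number of steps at which a critical point is met.

\begin{lemma}[Non-recurrent fibers are shrinking]\label{L:nonrec}
Let $E$ be a web. Let $X$ be a point or a full continuum that meets $J(f)$ and is disjoint from $E$ and from the closure of $\bigcup_{n\ge1}f^n(X)$. Suppose that $X$ has arbitrarily small neighborhoods whose boundary lies in some $E_n$. Then $X$ has a neighborhood whose pullbacks shrink uniformly.
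\end{lemma}

\begin{proof}
Choose a Jordan disk $\hat V\supset X$ disjoint from $E$ and from $\bigcup_{n\ge1}f^n(X)$, so small that each critical orbit either avoids $\hat V$ or has a point of $X$ in its closure. Call the critical points of the second kind \emph{relevant}. Choose an open set $V$ with $X\subset V\Subset\hat V$ and $\partial V\subset E_b$, where $b\ge1$.

The \emph{itinerary} of a point has the letter $1$ at the times when the orbit is in $V$, and $0$ otherwise. Pullbacks of $\hat V$ of order at least $b$ avoid $\partial V$. Hence all points in a pullback of order $r$ have the same itinerary at the times $0,\dots,r-b$. There is a $t_0$ such that every relevant itinerary has a $1$ at some time $t\le t_0$. For each $s$ there is also a $t(s)$ such that every relevant itinerary contains the block $0^s$ among its first $t(s)$ letters, since an orbit that comes very close to $X$ then stays outside $V$ for $s$ steps.

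Fix $s$. Let $Y$ be a pullback of $V$ of order $n$, with itinerary $e_0\dots e_{n-b}$. Given $m\le n$ with $f^m(Y)\subset V$, let $W_j$ be the pullback of $\hat V$ of order $m-j$ that contains $f^j(Y)$. A critical point in $W_j$ is relevant, and its itinerary begins with $e_j\dots e_{m-b}$.

Suppose first that $e_0\dots e_{n-b}$ contains $0^s$, and that the first occurrence starts at place $a$. Let $m$ be the least index in $[a+s+b,n-b]$ with $e_m=1$, and let $m=n$ if there is none. Then $m-b\ge a+s-1$. A critical point in $W_i\cap W_j$ with $i<j\le a$ would produce an occurrence of $0^s$ at place $a-(j-i)$. So each critical point is met at most once for $j\le a$. Now let $W_j$ contain a critical point, with $a<j\le m-b-t_0$. Then $e_{j+t}=1$ for some $t\le t_0$, which forces $j+t\in[a+s,a+s+b)$. Altogether at most $2d-2+2(b+t_0)$ steps are critical. This bound is independent of $s$, and $m\ge s$. Given $\eps>0$, Lemma~\ref{L:shrink} therefore lets us fix $s$ so that $\diam Y<\eps$ in this case.

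If $0^s$ does not occur, take $m=n$. Only the last $b+t(s)$ steps can be critical, so Lemma~\ref{L:shrink} gives $\diam Y<\eps$ for large $n$.
\end{proof}

For recurrent points we need box mappings. A \emph{complex box mapping} is a holomorphic map $\Phi\colon\mathcal U\to\mathcal V$ with finitely many critical points and the following properties. The set $\mathcal V$ is a finite union, and $\mathcal U$ an at most countable union, of Jordan disks with disjoint closures. Each component of $\mathcal U$ is equal to, or compactly contained in, a component of $\mathcal V$, and is mapped properly onto a component of $\mathcal V$. The pieces of $\Phi$ are the pullbacks of $\mathcal V$. The map is \emph{renormalizable} if an iterate restricts, between two pieces, to a polynomial-like map of degree at least $2$ with connected Julia set.

\begin{theorem}[Rigidity of box mappings {\cite{KvS,CDKvS}, \cite[\S3]{DS}}]\label{T:box}
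Let $\Phi$ be a non-renormalizable box mapping whose periodic points are all repelling. Suppose there is a $\delta>0$ such that every infinite orbit passes infinitely often through components of\/ $\mathcal U$ that are surrounded in $\mathcal V$ by an annulus of modulus $\delta$. Then every infinite nest of pieces shrinks to a point. \qed
\end{theorem}

\begin{lemma}[Trivial fibers are shrinking]\label{L:trivial}
Let $E$ be a web, and let $x\in J(f)\sm\bigcup_nE_n$ be non-periodic. If the pieces $P_n(x)$ are Jordan disks with diameters tending to zero, then $x$ is shrinking.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:nonrec} we may assume that $x$ is recurrent.

\step1{a protected piece}
Choose $V^0=P_m(x)\Subset P_0(x)$ so that every critical orbit avoids $V^0$ or has $x$ in its closure. Let $r_i$ be the first return time of $x$ to $V^i$, and let $V^{i+1}\ni x$ be the corresponding pullback of $V^i$. Since $x$ is not periodic, $r_i\to\infty$. A point of $\partial V^{i+1}\cap\partial V^i$ is eventually mapped to a point $w\in\partial V^0$ with $f^{r_i}(w)\in\partial V^0$. This is impossible for $r_i\ge m$, because then $f^{r_i}(w)\in E$. For such an $i$ we have $V:=V^{i+1}\Subset\hat V:=V^i$, and
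\begin{equation}\label{E:couple}
f^n(\partial V)\cap\hat V=\emptyset\qquad\text{for all }n\ge1.
\end{equation}
Indeed, for $n<r_i$ the piece $f^n(V)$ is disjoint from $\hat V$. For $n\ge r_i$ the set $f^n(\partial V)$ lies in the forward orbit of $\partial\hat V$.

A critical orbit that meets $\hat V$ enters $V$ infinitely often, for the first time after at most $t_0$ steps, say. In particular, no critical orbit meets $\partial V$.

\step2{a box mapping}
By \eqref{E:couple}, a pullback of $\hat V$ of positive order that meets $V$ is contained in $V$. So if we pull back $\hat V$ along a first landing or first return orbit to $V$, critical points can occur only at the first step and at the last $t_0+1$ steps. These pullbacks thus have bounded degree. By Lemma~\ref{L:shrink}, the first landing domains and the first return domains of $V$ form null families. Also, every first return domain is surrounded in $V$ by an annulus of modulus bounded below. The domains in either family are Jordan disks with disjoint closures, by \eqref{E:couple} and because $\partial V$ avoids the critical orbits.

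Let $\mathcal V$ be the union of $V$ and the landing domains that contain critical points. The first return map $\Phi$ to $\mathcal V$ is then a box mapping with the modulus condition of Theorem~\ref{T:box}. Its critical points are critical points of $f$.

If $\Phi$ were renormalizable, a critical orbit meeting $V$ would lie in a periodic cycle of non-degenerate continua that avoid all $E_n$. One of these continua would contain $x$, and hence lie in every $P_n(x)$, which is absurd. So $\Phi$ is not renormalizable. Deep pieces around a periodic point of $\Phi$ therefore give polynomial-like maps of degree one, so all periodic points are repelling. Thus Theorem~\ref{T:box} applies.

\step3{conclusion}
The pullbacks of $V$ form a forest under inclusion. Its roots are the landing domains. The children of each vertex are preimages of the return domains under one iterate of $f$, so they form a null family. If infinitely many pullbacks had diameter at least $\eps$, K\"onig's lemma would give an infinite nest of such pullbacks. The landing map would send it to a nest of pieces of $\Phi$ that does not shrink to a point, a contradiction.
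\end{proof}

\subsection{Null families of Fatou components}

\begin{lemma}[Shrinking boundaries give small components]\label{L:null}
Let $J(f)$ be connected, and let $U$ be an invariant attracting or parabolic component with locally connected boundary. If all non-periodic points of $\bigcup_nf^{-n}(\partial U)$ are shrinking, then the pullbacks of $U$ form a null family.
\end{lemma}

\begin{proof}
Let $U_1\neq U$ be a component of $f^{-1}(U)$. We first show that $\partial U_1$ contains no periodic point $\alpha$. Such a point would lie on $\partial U$; let $k$ be its period. The Riemann map $\phi$ of $U$ extends to the closed disk and semiconjugates a Blaschke product $B$ to $f$. On the circle, $B$ is conjugate to $z\mapsto z^\delta$ for some $\delta\ge2$. Since $f^k$ is injective near $\alpha$, the map $B^k$ sends the compact set $\phi^{-1}(\alpha)$ injectively into itself. By expansivity this set is finite, so it is permuted. Thus every point of $U$ near $\alpha$ has an $f^k$-preimage in $U$ near $\alpha$. By local injectivity, $U_1$ cannot accumulate at $\alpha$.

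So all points of $\partial U_1$ are shrinking. Divide the circle of prime ends of $U_1$ into $M$ arcs, each of whose images lies in an open set with shrinking pullbacks. A pullback $U'$ of $U_1$ covers $U_1$ with degree at most some constant $D$, because its orbit meets each critical point at most once before reaching $U_1$. Hence the connected set $\partial U'$ is covered by at most $DM$ pullbacks of these open sets, of the same order as $U'$. Its diameter therefore tends to zero with the order. So does $\diam U'$, as $U'$ avoids $U$. There are only finitely many choices of $U_1$.
\end{proof}

\section{Hedgehogs for polynomials (Theorem~\ref{D})}

\subsection{A uniform injectivity estimate}

Let $f$ be a monic polynomial of degree $d\ge 2$ with $f(0)=0$ and $f'(0)=\lambda=e^{2\pi i\theta}$, where $\theta$ has bounded type. Its Siegel disk $Z=Z_f$ is a quasidisk whose dilatation is bounded in terms of $d$ and $\theta$, and $\partial Z$ contains a critical point \cite{Zh1}. The polynomial is \emph{Zakeri} if all its critical points lie on $\partial Z$. The number $\theta$ is \emph{eventually golden mean} if all but finitely many entries of its continued fraction equal $1$.

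\begin{theorem}[Pseudo-Siegel bounds]\label{T:PS}
For each $d\ge2$ there is a $\Lambda$ with the following property. For every Zakeri polynomial of degree $d$ with eventually golden mean rotation number, $\ovl Z$ lies in a closed $\Lambda$-quasidisk $\hat Z$ whose interior contains no critical value. \qed
\end{theorem}

This is due to \cite{DL} for $d=2$ and to \cite[Theorem~A]{DLZ} for $d\ge3$. The quasidisk is the pseudo-Siegel disk $\hat Z^{-1}$ of these papers. The clause on critical values is the form in which we use its almost invariance under $f$: the fjords that are filled in to form $\hat Z$ stay away from the critical values, so that $\hat Z$ can be pulled back (compare the summary in \cite[\S2.1]{DLim}). We use Theorem~\ref{T:PS} only in Step~1 of the next proof.

\begin{proposition}[Uniform injectivity on Siegel disks]\label{P:inj}
For each $d\ge2$ there is a $\kappa>0$ such that every $f$ as above with eventually golden mean rotation number, Zakeri or not, satisfies
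\begin{equation}\label{E:inj}
|f(z)-f(z')|\ge\kappa\,|z-z'|^d\qquad\text{for all }z,z'\in\ovl Z .
\end{equation}
\end{proposition}

\begin{proof}
\step1{Zakeri polynomials}
Let $z,z'\in Z$. Join $f(z)$ to $f(z')$ in the interior of $\hat Z$ by an arc of diameter at most $\rho:=C(\Lambda)|f(z)-f(z')|$. The inverse of $f|_Z$ extends to this interior. So $z$ and $z'$ lie in one component of $\{|f-f(z)|\le\rho\}$. This set has logarithmic capacity $\rho^{1/d}$, hence $|z-z'|\le4\rho^{1/d}$. This proves \eqref{E:inj} for Zakeri polynomials, with $\kappa=4^{-d}/C(\Lambda)$.

\step2{the parameter space}
Fix $\theta$. Parametrize our polynomials by their critical points, that is, by
\[
\mathcal M:=\Big\{c\in\C^{d-1}: d\prod_i(-c_i)=\lambda\Big\},\qquad\dim\mathcal M=d-2 .
\]
Put $s=\min|c_i|$. The rescaled maps $f(sz)/s$ lie in a compact family of non-linear polynomials. By Siegel's theorem, $Z/s$ contains a disk of definite radius around $0$. It also has bounded diameter. Indeed, by compactness each rescaled map sends some circle $|z|=R$ of bounded radius into $|z|>R$, and no invariant curve can then have maximal modulus $R$.

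Let $\phi$ be the Riemann map of $Z$ with $\phi(0)=0$ and $\phi'(0)>0$. By the uniform quasidisk property, the maps $\phi/s$ form a precompact family of embeddings of the closed unit disk. Along a sequence that converges in $\mathcal M$, any limit of $\phi$ linearizes the limit polynomial and has a critical point on the boundary of its image. Hence $\phi$ depends continuously on $c$. For fixed $\tau\ne1$ with $|\tau|=1$, the function
\[
M(c):=\max_{|u|=1}\frac{|\phi(u)-\phi(\tau u)|^d}{|\phi(\lambda u)-\phi(\lambda\tau u)|}
\]
is thus continuous and $O(s^{d-1})$. It tends to zero as $c\to\infty$ in $\mathcal M$.

\step3{a local maximum principle}
Let $G=\log M+v$, where $v$ is smooth and strictly plurisubharmonic. Let $\mathcal B\subset\C^{d-1}$ be a closed ball, and let $I\subset\{1,\dots,d-1\}$. Suppose that $A\subset\mathcal M$ is an algebraic set whose components have dimension at least $|I|$, and that $c_j\notin\partial Z$ throughout $A\cap\mathcal B$ for all $j\notin I$. We claim that
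\[
G\le\max_{\mathcal M\cap\partial\mathcal B}G\qquad\text{on }A\cap\mathcal B .
\]

We use induction on $|I|$. If $I=\emptyset$, then $A\cap\mathcal B=\emptyset$. Otherwise, let $G|_{A\cap\mathcal B}$ attain its maximum at $c^*$, which we may assume to be interior to $\mathcal B$. Choose $i\in I$ with $c_i\in\partial Z$ at $c^*$.

Suppose that $c_i$ is preperiodic at parameters $c'\in A$ arbitrarily close to $c^*$. Each such $c'$ lies in a set $A\cap\{f^m(c_i)=f^n(c_i)\}$ with $m\neq n$. On this set $c_i\notin\partial Z$, so the induction hypothesis applies to it with $I\sm\{i\}$. Letting $c'\to c^*$ proves the claim.

If not, take a non-constant holomorphic disk in $A$ through $c^*$ on which $c_i$ is never preperiodic. The orbit of $c_i$ moves holomorphically over this disk and avoids $0$. By the $\lambda$-lemma, the motion extends to $\partial Z$ and commutes with the dynamics. The moving Jordan curve surrounds $0$, contains $c_i$, and is mapped homeomorphically onto itself. So it bounds the Siegel disk. The motion commutes with the rotation by $\theta$, hence with all rotations of $\partial Z$. Therefore $\log M$ is a maximum of harmonic functions on the disk. This contradicts the maximality of $G$ at $c^*$, and the claim follows.

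\step4{conclusion}
Choose $R$ with $M<\frac12\max M$ for $|c|\ge R$. For small $\eps>0$, the maximum of $\log M+\eps|c|^2$ over $\mathcal M\cap\{|c|\le R\}$ is attained at a point $c^\eps$ with $|c^\eps|<R$. Then
\[
G=\log M+\eps|c|^2-\tfrac\eps2|c-c^\eps|^2
\]
has a strict local maximum at $c^\eps$. Suppose that $c^\eps$ is not Zakeri. Then $I=\{i:c_i\in\partial Z\}$ has at most $d-2$ elements. Step~3, applied to $A=\mathcal M$ and a small ball around $c^\eps$, gives a contradiction. So $c^\eps$ is Zakeri, and letting $\eps\to0$ yields $\max M\le1/\kappa$.

As $\tau$ was arbitrary, \eqref{E:inj} holds on $\partial Z\times\partial Z$. For fixed $z'\in\ovl Z$, the rational function $(z-z')^d/(f(z)-f(z'))$ has no pole in $\ovl Z$. The maximum principle in each variable finishes the proof.
\end{proof}

\subsection{The limiting hedgehog}\label{S:limit}

Let $f$ be monic with connected Julia set, $f(0)=0$ and $f'(0)=e^{2\pi i\theta}$, where $\theta$ is irrational. Choose eventually golden mean numbers $\theta_n\to\theta$. Let $f_n$ be obtained from $f$ by changing the linear coefficient to $e^{2\pi i\theta_n}$, and let $Z_n$ be its Siegel disk. Along a subsequence, $\ovl Z_n$ converges in the Hausdorff metric to a continuum $H$. It contains $0$ and a critical point, and $f(H)=H$. By \eqref{E:inj}, $f$ is injective on $H$.

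If $z\in H$ is not a critical point of $f^k$, then for a small disk $D$ around $z$ and all large $n$,
\begin{equation}\label{E:local}
D\cap f_n^{-k}(\ovl Z_n)=D\cap\ovl Z_n,\qquad D\cap f^{-k}(H)=D\cap H .
\end{equation}
Indeed, a point of $\ovl Z_n$ or of $H$ whose $k$-th image is close to $f^k(z)$ must be close to $z$, by injectivity on $H$. Near $z$ the maps $f_n^k$ and $f^k$ are injective.

\begin{lemma}[Accesses to the hedgehog rotate]\label{L:rot}
Let $W\subset\Cc$ be a continuum that contains $\infty$ and meets $H$, and let $k\ge1$. There is an $m$ such that $W_m:=\bigcup_{j=0}^mf^{-j}(W)$ has the following property. Suppose that $z\in H$ is not critical for $f^k$, and that $z,f^k(z)\notin W_m$. Then for $w\notin H$ sufficiently close to $z$, no path in $\Cc\sm(H\cup W_m)$ joins $w$ to $f^k(w)$.
\end{lemma}

\begin{proof}
Choose $m$ so that, for large $n$, any $m+1$ consecutive points of an orbit on $\partial Z_n$ meet both open arcs between any $x\in\partial Z_n$ and $f_n^k(x)$. Take $D$ as in \eqref{E:local}, so small that $\ovl D$ and $f^k(\ovl D)$ avoid $W_m$. Suppose that $w\in D\sm H$ and that such a path exists.

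For large $n$, let $\sigma\subset D$ be a segment from $w$ to a point $x\in\partial Z_n$ that meets $\ovl Z_n$ only at $x$. Consider the union of $\sigma$, the given path, the segment $[f^k(w),f_n^k(w)]$, and $f_n^k(\sigma)$. By \eqref{E:local}, it contains an arc $\Gamma$ from $x$ to $f_n^k(x)$ that otherwise avoids $\ovl Z_n$. The distance from $\Gamma$ to $W_m$ is bounded below independently of $n$. Close $\Gamma$ by an arc through $Z_n$. The resulting Jordan curve separates one of the two arcs of $\partial Z_n\sm\{x,f_n^k(x)\}$ from $\infty$.

Choose $\eps_n\to0$ larger than the distance from $W$ to $\ovl Z_n$. Remove from $W$ the open $\eps_n$-neighborhood of $\ovl Z_n$, take the component containing $\infty$, and add a shortest segment to $\ovl Z_n$. This gives a continuum $W'\ni\infty$ that is $\eps_n$-close to a subset of $W$ and meets $\ovl Z_n$ in a single point $x'$. For $j\le m$, let $x'_j$ be the $f_n^j$-preimage of $x'$ in $\partial Z_n$. The component of $f_n^{-j}(W')$ through $x'_j$ contains $\infty$ and meets $\ovl Z_n$ only at $x'_j$. For large $n$ it avoids $\Gamma$. But some $x_j'$ is separated from $\infty$ by our Jordan curve, a contradiction.
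\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
The component of the filled Julia set that contains the fixed point is the filled Julia set of a polynomial-like restriction. By straightening \cite{DH}, we may thus assume that $f$ and $H$ are as above.

An attracting cycle has a neighborhood that avoids $\ovl Z_n$ for large $n$, so it avoids $H$. Suppose that $z\in H$ is a repelling or parabolic periodic point. Some external ray, of period $k$ say, lands at $z$. Let $W$ be a half-line from $\infty$ that meets $H$ in one point, not on the cycle of $z$. For $w$ on the ray near $z$, the part of the ray between $w$ and $f^k(w)$ contradicts Lemma~\ref{L:rot}. So $H$ contains no such points.

By the separation lemma of Goldberg, Milnor and Poirier \cite[\S3]{Ki}, every Cremer point other than $0$ and every Siegel disk not containing $0$ is separated from $0$ by finitely many closed periodic rays. These avoid $H$. So $H$ meets neither such a point nor the closure of such a disk.

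If $0$ has a Siegel disk $\Delta$, then $H$ crosses all its invariant circles, so $\ovl\Delta\subset H$. We claim that no other Fatou component $U$ satisfies $U\cap H\ne\emptyset$ or $\partial U\subset H$. This condition passes to forward images. For a periodic component other than $\Delta$, it contradicts the last two paragraphs, because the boundary of an attracting or parabolic periodic component contains a repelling or parabolic periodic point. For $U\ne\Delta$ with $f(U)=\Delta$, injectivity gives $U\cap H=\emptyset$, and then $\partial U\subset H$ contradicts \eqref{E:local}. The claim follows.

A hole of $H$ would lie in a Fatou component satisfying this condition. So $H$ is full. Its interior is $\Delta$ or empty, so its critical points lie on $\partial H$.
\end{proof}

\subsection{Connecting the hedgehog to infinity}\label{S:walls}

We do not know whether any external ray lands on $H$. Instead, we reach $\infty$ along a chain of preimages of $H$ that converges to a periodic point. The other critical orbits may accumulate on all these preimages, so the chain has to be chosen with care.

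\begin{proposition}[Periodic walls]\label{P:wall}
Let $f$ and $H$ be as in Section~\ref{S:limit}, and let $\beta$ be a repelling or parabolic fixed point. There is a continuum $W\ni\infty$ such that:
\begin{enumerate}
\item $W\cap H$ is finite and non-empty, and contains no periodic point;
\item the set $H\cup\bigcup_{n\ge0}f^n(W)$ is closed, and each of its points escapes to $\infty$, or eventually lands in $H$, or is a repelling periodic point different from $\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
\step1{a continuum that avoids the critical orbits}
Let $B$ be the closure of $f^{-1}(H)\sm H$. By \eqref{E:local}, $B\cap H$ consists of critical points. Let $c\in H$ be critical. Every point of $H\sm\{f(c)\}$ near $f(c)$ has at least two preimages near $c$, at most one of which is in $H$. Hence $c\in B$, and $f\colon B\to H$ is an open map. An open map from a compact space to a continuum sends each component onto that continuum \cite{Why}. So the component $B_0$ of $B$ containing $c$ satisfies $f(B_0)=H$.

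No critical point in $H$ is periodic. So we can choose $j$ such that no critical orbit visits $B_0$ at a time $\ge j$, and every critical orbit that meets $H$ is in $H$ at time $j$. Let $y\in H$ satisfy $f^j(y)=c$, and let $B_1$ be the component of $f^{-j}(B_0)$ containing $y$. Then $f^{j+1}(B_1)=H\ni c$, so some component $B_2$ of $f^{-j-1}(B_0)$ meets $B_1$. The continuum $Y:=B_1\cup B_2$ avoids all critical orbits. It meets $H$ in finitely many points, all of them precritical, and $f^{j+1}(Y)=H\cup B_0$.

Since $y$ is not a critical value, it has distinct preimages in $H$ and in $B_0$. With $g:=f^{j+2}$, there are therefore distinct points $y_1,y_2\in Y$ with $g(y_1)=g(y_2)=y$.

The holes of $Y$ also avoid the critical orbits. Indeed, a hole $O$ lies in the full set $g^{-1}(H)$. If it met a critical orbit, then $f^j(O)$ would lie in a Fatou component that meets $H$, hence in $\Delta$. Then $f^j(\partial O)$ would lie in the finite set $H\cap f^j(Y)$, which is absurd.

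\step2{a tree of pullbacks}
All inverse branches of iterates of $g$ are defined near the hull of $Y$. For words $w$ in the letters $1,2$, define branches $h_w$ of $g^{-|w|}$ by $h_\emptyset=\mathrm{id}$ and $h_{wi}(y)=h_w(y_i)$. By induction, $g\circ h_{iw}=h_w$, and different words of the same length give different branches. Also $h_w(Y)$ meets $h_{wi}(Y)$.

Choose $\ell$ so that $1.1^\ell/2$ exceeds the number of critical values of $g$ and
\[
\sum_{k\ge\ell}1.1^k(2/3)^{k-1}\le1/2 .
\]
Let $\Omega\supset Y$ be a bounded Jordan disk without critical values of $g^\ell$. Let $a$ bound the areas of all sets $g^{-n}(\Omega)$. Call a word $w$ of length $n\ge\ell$ \emph{forbidden} if $h_w$ extends to $\Omega$, and $h_w(\Omega)$ contains a critical value of $g$ or has area greater than $2a\cdot1.1^{-n}$. For fixed $n$ these images are disjoint, so at most $1.1^n$ words of length $n$ are forbidden.

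Call a word \emph{allowed} if it has no forbidden subword. By induction on the length, $h_w$ extends to $\Omega$ for every allowed $w$. By Koebe's theorem,
\begin{equation}\label{E:exp}
|h_w'(y)|\le C\rho^{|w|},\qquad\diam h_w(Y)\le C\rho^{|w|},\qquad\text{where }\rho:=1.1^{-1/2}.
\end{equation}

Let $a_n$ be the number of allowed words of length $n$. We show that $a_{n+1}\ge\frac32a_n$ by a counting argument of Golod--Shafarevich type (compare \cite{Mil}). Appending a letter to an allowed word gives an allowed word unless the result ends in a forbidden word. So, by induction,
\[
a_{n+1}\ge2a_n-\sum_{\ell\le k\le n+1}1.1^k\,a_{n+1-k}\ge a_n\Big(2-\sum_{k\ge\ell}1.1^k(2/3)^{k-1}\Big)\ge\tfrac32a_n .
\]
The space $\Sigma$ of two-sided sequences without forbidden subwords thus has positive entropy under the shift $\sigma$. Let $\mu$ be an ergodic measure on $\Sigma$ with positive entropy.

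\step3{the limit measure}
For $\omega\in\Sigma$, write $h^\omega_n:=h_{\omega_1\dots\omega_n}$. By \eqref{E:exp}, the limit $\pi(\omega):=\lim h_n^\omega(y)$ exists and is continuous in $\omega$, and $g\circ\pi=\pi\circ\sigma$. The set
\[
X_n(\omega):=\{\pi(\omega)\}\cup\bigcup_{l\ge n}h_l^\omega(Y)
\]
is a continuum of diameter $O(\rho^n)$.

For $i\le n$, the point $g^i(h_n^\omega(y))$ is $O(\rho^{n-i})$-close to $\pi(\sigma^i\omega)$. So for $\mu$-generic $\omega$, these orbit segments equidistribute to $\nu:=\pi_*\mu$. By \eqref{E:exp} and the upper semicontinuity of $\log|g'|$, we get $\int\log|g'|\,d\nu\ge-\log\rho>0$.

Moreover, $\nu$ is not the point mass at $\beta$. Otherwise $\pi\equiv\beta$ on the support of $\mu$. Since $g$ is injective near $\beta$, the point $h_n^\omega(y)$, and hence the word $\omega_1\dots\omega_n$, would be determined by a bounded number of its last letters. Then $\mu$ would have zero entropy.

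\step4{closing up}
For an ergodic measure with positive Lyapunov exponent, almost every backward orbit admits univalent inverse branches on a fixed disk, with images whose diameters tend to zero \cite[\S11.2]{PU}. So we can choose an $\omega$ that is recurrent under $\sigma^{-1}$, and a disk $D\not\ni\beta$ around $\pi(\omega)$, as follows. For each $n$, the branch $\psi_n$ of $g^{-n}$ sending $\pi(\omega)$ to $\pi(\sigma^{-n}\omega)$ is defined on $D$, and $\diam\psi_n(D)\to0$.

Choose $m$ so that $X_m(\omega')\subset D$ whenever $\omega'\in\Sigma$ agrees with $\omega$ in the places $1,\dots,m$. By recurrence, choose $n$ so that $\omega':=\sigma^{-n}\omega$ agrees with $\omega$ in these places and $\psi_n(D)\Subset D$. The fixed point $\gamma\in D$ of $\psi_n$ is a repelling periodic point of $f$, different from $\beta$.

The continuum $X_{n+m}(\omega')$ contains $\pi(\omega')$ and is mapped by $g^n$ onto $X_m(\omega)\subset D$. So it lies in $\psi_n(D)$, and $\psi_n$ sends $h_m^{\omega'}(y)=h_m^\omega(y)$ to $h_{n+m}^{\omega'}(y)$. These two points are joined by the continuum $Y^*:=\bigcup_{m\le l<n+m}h_l^{\omega'}(Y)\subset D$. Let $R$ be a periodic external ray landing at $\gamma$. Then
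\[
W:=\bigcup_{l<m}h_l^{\omega'}(Y)\ \cup\ \bigcup_{k\ge0}\psi_n^k(Y^*)\ \cup\ \ovl R
\]
is a continuum that contains $y\in H$ and $\infty$. Each of its pullbacks of $Y$ meets $H$ in finitely many points, all precritical, and all but finitely many of these pullbacks are close to $\gamma\notin H$. This proves (1). The set $g^n(W)$ lies in the union of $W$ and a compact set that is mapped into $H$ by an iterate. This proves (2).
\end{proof}

\section{Proof of shrinking for polynomials (Theorem~\ref{C})}

Let $f$ be a polynomial with connected Julia set and filled Julia set $K(f)$. We need two known results.

\begin{theorem}[Bounded Fatou components \cite{RY}]\label{T:RY}
Every bounded invariant attracting or parabolic component $U$ is a Jordan disk. For a suitable iterate of $f$ there is a web whose pieces are Jordan disks, which meets $J(f)$ only in preperiodic points, and which has the following property. Every non-preperiodic point of $\partial U$ has an iterate $x$ with $\diam P_n(x)\to0$. \qed
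\end{theorem}

The web is the puzzle graph of Roesch and Yin, with its attracting disk or petal and the outside of its equipotential filled in. The pieces around $x$ shrink to the limb attached at $x$, and a point whose iterates all carry non-trivial limbs is preperiodic.

\begin{theorem}[Fixed points in invariant continua {\cite[Theorem~7.5.2]{BFMOT}}]\label{T:fix}
Let $X\subset K(f)$ be a non-degenerate full continuum with $\partial X\subset J(f)$ and $f(X)\subset X$. Then $X$ contains an invariant parabolic component, or a fixed point that is neither repelling nor parabolic, or a repelling or parabolic fixed point at which a non-fixed ray lands. \qed
\end{theorem}

\begin{proposition}[Periodic points can be isolated]\label{P:isolate}
Let $\beta$ be a repelling fixed point or a fixed point with multiplier $1$, and suppose that all rays landing at $\beta$ are fixed. Then there is a web $E$ that contains no iterated preimage of $\beta$ other than possibly $\beta$, such that $\beta$ has arbitrarily small neighborhoods with boundary in some $E_n$.
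\end{proposition}

\begin{proof}
\step1{the web}
Let $E$ be the union of the following sets.
\begin{enumerate}
\item[(a)] The closed outside of an equipotential, including $\infty$.
\item[(b)] For each irrationally indifferent fixed point, its hedgehog $H$ and the forward orbit of a wall $W$ from Proposition~\ref{P:wall}.
\item[(c)] For each repelling or parabolic fixed point at which non-fixed rays land, the closures of these rays.
\item[(d)] For each bounded invariant attracting or parabolic component $U$, a closed forward invariant disk around the attracting point, or a closed attracting petal. To this we add the forward orbit of a Jordan curve $\Gamma_U$ through $\infty$. It consists of two periodic rays landing at distinct repelling points of $\partial U\sm\{\beta\}$, and of an arc in $U$ that joins these points and is invariant under an iterate near its ends.
\end{enumerate}
The curves in (d) exist because $f|_{\ovl U}$ is conjugate to a Blaschke product. Every compact subset of $U$ is eventually mapped into the disk or petal, so the set in (d) is closed. Thus $E$ is a web. Every point of $E\cap J(f)$ is periodic or lands in a hedgehog, which gives the assertion about preimages of $\beta$.

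If $\beta$ is repelling, then $\beta\notin E$, and we put $Q_n:=P_n(\beta)$. If $\beta$ is parabolic with $q$ petals, then near $\beta$ the set $E$ consists of the $q$ petals. We choose them with opening angle $\pi/q$. The complement of $E_n$ near $\beta$ then consists of $q$ sectors around the repelling directions. We fix one direction, and let $Q_n$ be the piece of depth $n$ that contains its sector.

In both cases $Q_{n+1}\subset Q_n$ and $f(Q_{n+1})\subset Q_n$. So $X:=\bigcap_n\ovl{Q_n}$ is a continuum or a point, with $\beta\in X\subset K(f)$ and $f(X)\subset X$. Each bounded Fatou component is either exhausted by the interiors of the $E_n$ or disjoint from all $E_n$. It is therefore disjoint from $X$ or contained in $X$. Hence the hull $\hat X$ is forward invariant, and $\partial\hat X\subset J(f)$.

\step2{$X=\{\beta\}$}
We exclude the alternatives of Theorem~\ref{T:fix} for $\hat X$.

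For $U$ as in (d), the set $X$ lies on one closed side of $\Gamma_U$. The other side is unbounded and meets $U$. So $U$ is not contained in $\hat X$, and hence is disjoint from it.

Let $\alpha$ be a fixed point as in (c). If $\alpha\in\hat X$, then $\alpha\in X$. The set $X\sm\{\alpha\}$ lies in one of the sectors between the rays at $\alpha$, and it has points arbitrarily close to $\alpha$. These points are mapped into a different sector, a contradiction.

Let $H$ and $W$ be as in (b), and suppose that $z\in X\cap H$. The set $X\cap H$ is forward invariant. The points of $W\cap H$ and the critical points in $H$ are finite in number and not periodic. So we may assume that the orbit of $z$ avoids them. Let $m$ be given by Lemma~\ref{L:rot} for $k=1$, and take $w\in Q_{m+1}$ close to $z$. Both $w$ and $f(w)$ lie in $Q_m$, which is a domain disjoint from $H\cup W_m$. This contradicts the lemma, so $X\cap H=\emptyset$. Since $H$ is connected and meets $J(f)$, it does not lie in a hole of $X$ either.

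Thus $X=\{\beta\}$. In the repelling case, the $Q_n$ are the required neighborhoods. In the parabolic case, take the $q$ pieces $Q_n$ for all repelling directions, together with the part of $E_n$ in a small disk around $\beta$. Their union is a small neighborhood of $\beta$ with boundary in $E_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $\beta$ be a repelling or parabolic periodic point. After passing to an iterate, Proposition~\ref{P:isolate} applies. Pulling back its neighborhoods, we see that every non-periodic iterated preimage of $\beta$ satisfies the hypotheses of Lemma~\ref{L:nonrec}, and so is shrinking. If $\beta$ is repelling, it is shrinking by Lemma~\ref{L:global}.

Now let $x$ lie on the boundary of a bounded attracting or parabolic component. After passing to an iterate, this component is eventually mapped to an invariant one, say $U$. Periodic points on $\partial U$ are repelling or parabolic, by the Snail Lemma. So the case of preperiodic $x$ has just been treated. Otherwise, an iterate of $x$ is shrinking by Theorem~\ref{T:RY} and Lemma~\ref{L:trivial}, and then so is $x$. The last assertion follows from Lemma~\ref{L:null}.
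\end{proof}

\section{Proof of uniform rigidity for Newton maps (Theorems~\ref{A} and~\ref{B})}

\subsection{Proof of Theorem~\ref{A}}

Newton maps of degree $2$ are hyperbolic with a quasicircle as Julia set, so we assume that the degree is at least $3$. The Julia set is connected \cite{Sh}. A surgery in the root basins makes all critical orbits in these basins land on roots \cite[\S4.1]{DS}. It is given by a homeomorphism of the sphere that conjugates the dynamics near the complement of the root basins, so it does not affect our statements. We assume that it has been performed. The following theorem collects what we need from \cite{DLSS} and \cite[Theorem~A, \S4, \S5.2]{DS}.

\begin{theorem}[Newton puzzles and their fibers]\label{T:DS}
There are an iterate $g$ of $N_p$ and a web $E$ for $g$ whose pieces are Jordan disks, such that $E\cap J(g)$ is a finite set of iterated preimages of $\infty$ and the following hold.
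\begin{enumerate}
\item Every iterated preimage of $\infty$ has arbitrarily small neighborhoods with boundary in some $E_n$.
\item For every other point $x$ outside the root basins, the fiber $\bigcap_n\ovl{P_n(x)}$ lies in every $P_n(x)$. It is either $\{x\}$ or is eventually mapped onto one of the finitely many little Julia sets.
\item All components of root basins have locally connected boundaries. A boundary point with non-trivial fiber is eventually mapped to the landing point of a periodic internal ray. \qed
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{A}]
\step1{points outside the little Julia sets}
A non-trivial non-periodic fiber is a full continuum that meets $J(g)$. Its forward orbit consists of finitely many other fibers. By Lemma~\ref{L:nonrec}, it has a neighborhood whose pullbacks shrink. Every such fiber is a pullback of one of the finitely many that $g$ maps directly onto a little Julia set. So the non-trivial fibers form a null family.

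A non-periodic Julia point with trivial fiber that never lands on $\infty$ is shrinking by Lemma~\ref{L:trivial}. Iterated preimages of $\infty$ outside the finite set $E\cap J(g)$ are shrinking by Lemma~\ref{L:nonrec}. For any iterated preimage $x\neq\infty$ of $\infty$, all points of $g^{-n}(x)$ are of this kind when $n$ is large, so $x$ is shrinking as well.

The point $\infty$ is repelling. So is every other periodic point with trivial fiber, because deep pieces around it give a polynomial-like map of degree one. These points are shrinking by Lemma~\ref{L:global}, applied to an iterate.

\step2{points of a little Julia set}
Let $K$ be the filled Julia set of a polynomial-like restriction $G$ of $g^k$, as in Theorem~\ref{T:DS}(2). The set $g^{-k}(K)\sm K$ consists of non-periodic fibers. By Step~1 and Lemma~\ref{L:global}, a point of $K$ is shrinking for $N_p$ if and only if it is shrinking for $G$, or equivalently for the straightening of $G$. This proves the dichotomy.

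It remains to check the last two assertions for $z\in K$. If $z$ is eventually mapped to a repelling cycle, then Theorem~\ref{C} applies. Suppose that $z$ is not a parabolic periodic point and lies on the boundary of an attracting or parabolic component $U$. If $U$ is not in a root basin, then it avoids all $E_n$. It thus lies in the fiber $K$, and Theorem~\ref{C} applies. If $U$ is in a root basin, then $z$ is eventually mapped to a repelling or parabolic cycle, by Theorem~\ref{T:DS}(3) and the Snail Lemma. Theorem~\ref{C} covers both cases.
\end{proof}

\subsection{Proof of Theorem~\ref{B} and Corollary~\ref{C:cubic}}

\begin{proof}[Proof of Theorem~\ref{B}]
Every periodic Fatou component is the immediate basin of a root or lies in a little Julia set. So the attracting and parabolic components have locally connected boundaries, by Theorems~\ref{T:DS}(3) and~\ref{T:RY}. They form a null family by Theorem~\ref{A} and Lemma~\ref{L:null}, applied to an iterate.

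By Whyburn's criterion, the condition on Siegel components is necessary. Conversely, suppose that it holds in each little Julia set. Every Siegel component lies in a non-trivial fiber, and this fiber is mapped onto a little Julia set by some iterate. So all Siegel components have locally connected boundaries, and those in any one fiber form a null family. The non-trivial fibers form a null family by Theorem~\ref{A}. Hence so do all Siegel components, and Whyburn's criterion applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:cubic}]
A cubic Newton map has at most one critical point outside the root basins, counted with multiplicity. Its little Julia sets therefore come from quadratic-like restrictions (see \cite{Roe}), and the second assertion follows from the first. By Theorem~\ref{B} and straightening, it suffices to verify the condition on Siegel components for a quadratic polynomial $q$ with a Siegel cycle.

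\step1{a fixed Siegel disk $\Delta$}
The boundary of $\Delta$ is a Jordan curve for every rotation number; see \cite{Lim}, which builds on \cite{DLL}. By \cite[Theorem~A(1) and \S1.3.2]{DLim}, there are a constant $\Lambda$ and a bounded set $\hat B$ with interior disjoint from $\Delta$, with the following property. Each Fatou component that first reaches $\Delta$ after $n+1$ steps lies in a $\Lambda$-quasidisk that $q^n$ maps onto $\hat B$.

A $\Lambda$-quasidisk contains a round disk of comparable diameter. So if the components did not form a null family, infinitely many of these quasidisks would contain a common disk $D$. Then $q^n(D)$ would lie in the interior of $\hat B$ for infinitely many $n$. Hence $D$ would lie in the interior of the filled Julia set and would eventually be mapped into $\Delta$, a contradiction.

\step2{a cycle of period $k>1$}
Here $q^k$ has a quadratic-like restriction with a fixed Siegel disk. Let $K_0$ be its filled Julia set. Two different images $q^j(K_0)$ meet at most in a repelling periodic point \cite{DH,McM}. The closure of the critical orbit lies in the images of the hedgehog in $K_0$, and these contain no repelling periodic point. It is therefore disjoint from $q^{-k}(K_0)\sm K_0$, which is a finite union of full continua. By Lemma~\ref{L:shrink}, the pullbacks of these continua form a null family. By Step~1, the Siegel components in $K_0$ and in any one of these pullbacks are Jordan disks that form a null family. Every other Siegel component is a preimage of one of these under some $q^j$ with $j<k$. This completes the proof.
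\end{proof}

\end{document}
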